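\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[margin={2.8cm,3.5cm}]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\R^N}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jp}[1]{\langle #1\rangle}
\let\le=\leqslant
\let\ge=\geqslant
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

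\begin{document}

\title[Fall to the centre for NLS with inverse-square potential]
{Fall to the centre and new blow-up rates for the $L^2$ critical NLS with inverse-square potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider blow-up above the ground state mass for
\[
i\partial_tu+\Delta u+\frac{c}{|x|^2}u+|u|^{\frac4N}u=0,
\]
where $N\ge3$ and $0<c\le c_*=\frac{(N-2)^2}4$. We show that a soliton of the equation without
potential can fall into the singularity along a logarithmic spiral, shrinking at a rate set by the
pitch of the spiral. This produces the blow-up rate $(T-t)^{-\theta}$ for every
$\theta\in(\frac12,\frac12+\frac1{\sqrt N}]$ if $N\ge5$, and for every
$\theta\ge\frac12+\frac1{\sqrt3}$ if $N=3$. Any number of solitons can fall together, each at its own
rate. For $N=3$ we also obtain exponential rates, in finite and in infinite time. For $c<c_*$, we then
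prove that the mass of the free soliton is the minimal mass at which the variance can have a simple
zero at the blow-up time. At this mass, every such solution is a single falling soliton.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the formation of singularities for the focusing $L^2$ critical nonlinear
Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu+\Delta u+Wu+f(u)=0,\qquad W(x)=\frac c{|x|^2},\quad f(u)=|u|^{p-1}u,\quad p=1+\frac4N,
\end{equation}
on $\rn$, with $N\ge3$ and $0<c\le c_*=(N-2)^2/4$. The flow conserves the \emph{mass} $\|u\|_{L^2}$
and the \emph{energy}
\[
E(u)=\frac12H(u)-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1},\qquad H(u)=\int_{\rn}\big(|\nabla u|^2-W|u|^2\big)dx.
\]
The energy space $\cH$ is the completion of $H^1(\rn)$ for the norm $(H(u)+\|u\|_{L^2}^2)^{1/2}$. It
embeds in $L^{p+1}(\rn)$ and in $H^1_{\rm loc}(\rn\setminus\{0\})$, and equals $H^1(\rn)$ if $c<c_*$.
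Each datum in $\cH$ gives a unique maximal solution in $C(I,\cH)\cap C^1(I,\cH^*)$, which exists as
long as $H(u(t))$ stays bounded; see \cite{suzuki} and \cite[Theorem~3 and Section~6]{mnn}. By the
Strichartz estimates and the argument of \cite[Section~4.2]{cazenave}, uniqueness also holds among weak
solutions in $L^\infty_{\rm loc}(I,\cH)$.

Csobo and Genoud \cite{cg} proved, for $c<c_*$, that solutions with mass below the ground state mass
$M_{\rm gs}$ of \eqref{nls} are global. They also showed that the blow-up solutions of mass $M_{\rm gs}$
are the pseudo-conformal images of the ground states. These sit at the origin and blow up at the rate
$(T-t)^{-1}$. Mukherjee, Nam and Nguyen \cite{mnn} proved the uniqueness of the ground state and treated
$c=c_*$. Mass concentration was studied in \cite{bd}, and scattering below $M_{\rm gs}$ in \cite{scat}.
We ask which singularities occur above $M_{\rm gs}$, and whether the potential creates any of its own.

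The natural comparison is with the case $c=0$. Let $Q$ be the positive radial $H^1$ solution of
$\Delta Q-Q+Q^p=0$, which we call the \emph{free soliton}, and let $M_0=\|Q\|_{L^2}$. For $c=0$ and mass
slightly above $M_0$, and under a spectral property, Merle and Rapha\"el \cite{mr,raphael} showed that
a solution blowing up at time $T$ satisfies
\begin{equation}\label{gap}
\text{either}\quad\|\nabla u(t)\|_{L^2}\approx\Big(\frac{\log|\log(T-t)|}{T-t}\Big)^{1/2}
\quad\text{or}\quad\|\nabla u(t)\|_{L^2}\gtrsim\frac1{T-t}.
\end{equation}
Since \eqref{nls} retains the scaling and pseudo-conformal symmetries, one might expect the same gap
between the exponents $\frac12$ and $1$. We shall see that for $N\ge5$ it fails, for every $c\in(0,c_*]$.

The mechanism is the following. A narrow free soliton with centre $X(t)\ne0$ and width $\lambda(t)$
formally obeys
\begin{equation}\label{newton}
\ddot X=2\nabla W(X),\qquad\ddot\lambda=\frac2N\,\Delta W(X)\,\lambda.
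\end{equation}
Hardy's inequality prevents a linear wave from falling to the centre, but a classical particle can fall
however small $c$ is. Indeed, for $\Omega\ge0$ and orthonormal vectors $e,e'$, the first equation has
the solution
\begin{equation}\label{spiral}
X(t)=r\sqrt{T-t}\,\big(\cos(\Omega\tau)e+\sin(\Omega\tau)e'\big),\qquad
\tau=\log\frac1{T-t},\qquad r^4=\frac{16c}{1+4\Omega^2}.
\end{equation}
The second equation is then solved by $\lambda=(T-t)^{\theta(\Omega)}$, where
\begin{equation}\label{theta}
\theta(\Omega)=\frac12+\sqrt{\frac{1+(4-N)\Omega^2}N}.
\end{equation}
Our first result states that these formal solutions are realized by the equation.

\begin{theorem}\label{spiral.thm}
Let $0<c\le c_*$, $T\in\R$ and $k\ge1$. Let $X_1,\dots,X_k$ be spirals of the form \eqref{spiral} with
$1+(4-N)\Omega_j^2>0$, such that $\inf_{t<T}|X_j(t)-X_l(t)|/\sqrt{T-t}>0$ for $j\ne l$. Let
$\lambda_j(t)=\kappa_j(T-t)^{\theta(\Omega_j)}$, with $\kappa_j>0$. Then there exist $t_0<T$, real
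functions $\gamma_j$ and a solution $u\in C([t_0,T),\cH)$ of \eqref{nls} such that, as $t\uparrow T$,
\begin{equation}\label{asym}
\Big\|u(t)-\sum_{j=1}^k\frac{e^{i\gamma_j(t)}}{\lambda_j(t)^{N/2}}
Q\Big(\frac{\cdot-X_j(t)}{\lambda_j(t)}\Big)\Big\|_{L^2}\to0,\qquad
H(u(t))\sim\|\nabla Q\|_{L^2}^2\sum_{j=1}^k\lambda_j(t)^{-2}.
\end{equation}
\end{theorem}

The separation condition is automatic when the $\Omega_j$ are distinct. For $k=1$ we obtain solutions of
mass exactly $M_0$ with $H(u(t))^{1/2}\sim(T-t)^{-\theta}$, for
\[
\text{every }\theta\in\Big(\frac12,\frac12+\frac1{\sqrt N}\Big]\text{ if }N\ge5,
\qquad\text{every }\theta\in\Big[\frac12+\frac1{\sqrt3},\infty\Big)\text{ if }N=3.
\]
The first range lies inside the gap \eqref{gap}. By Hardy's inequality and the variational
characterization of the ground states, $(1-c/c_*)^{N/4}M_0\le M_{\rm gs}<M_0$. So for small $c$ these
rates occur just above the ground state mass. For $N=4$ the potential is harmonic away from the origin,
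and $\theta=1$.

In dimension three, circular orbits give much faster concentration.

\begin{theorem}\label{exp.thm}
Let $N=3$, $0<c\le c_*$, $\sigma>0$ and $T\in\R$. There exist solutions $u\in C([t_0,\infty),\cH)$ and
$\wt u\in C([t_1,T),\cH)$ of \eqref{nls}, both of mass $M_0$, such that
\[
H(u(t))^{1/2}\sim e^{\sigma t}\ \text{ as }t\to\infty,\qquad
H(\wt u(t))^{1/2}\sim\frac1{T-t}\exp\Big(\frac\sigma{T-t}\Big)\ \text{ as }t\uparrow T.
\]
\end{theorem}

We next show that $M_0$ is a second sharp threshold for \eqref{nls}. Let $c<c_*$ and
$\Sigma=\{u\in H^1:xu\in L^2\}$. For solutions in $\Sigma$, the variance $\Gamma(t)=\|xu(t)\|_{L^2}^2$
satisfies $\Gamma''=16E(u)$; see \cite{cg,mnn}. Suppose that the whole solution collapses to the origin,
in the sense that $\Gamma(t)\to0$ as $t\uparrow T$. Then
\begin{equation}\label{collapse}
\Gamma(t)=D(T-t)+8E(u)(T-t)^2\quad\text{for some }D\ge0.
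\end{equation}
Pseudo-conformal solutions have $D=0$, whereas a classical fall along \eqref{spiral} has $D>0$.

\begin{theorem}\label{min.thm}
Let $0<c<c_*$, and consider solutions $u\in C([t_0,T),\Sigma)$ of \eqref{nls} satisfying \eqref{collapse}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\|u\|_{L^2}<M_0$, then $D=0$. In particular, $E(u)>0$ and
$\|\nabla u(t)\|_{L^2}\gtrsim(T-t)^{-1}$.
\item There exist such solutions with $\|u\|_{L^2}=M_0$, $D>0$ and any prescribed energy.
\item If $\|u\|_{L^2}=M_0$ and $D>0$, there exist $\gamma(t)\in\R$, $\lambda(t)>0$ and $X(t)\in\rn$
such that, as $t\uparrow T$,
\[
e^{-i\gamma(t)}\lambda(t)^{N/2}u\big(t,X(t)+\lambda(t)\,\cdot\,\big)\to Q\ \text{ in }H^1,\qquad
\frac{|X(t)|}{\sqrt{T-t}}\to\frac{\sqrt D}{M_0},\qquad\frac{\lambda(t)}{\sqrt{T-t}}\to0.
\]
\end{enumerate}
\end{theorem}

No symmetry or closeness to a soliton is assumed here. In particular, for negative energy, Glassey's
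upper bound \cite{glassey} on the blow-up time is never attained below the mass $M_0$, and it is
attained at $M_0$.

Let us relate these results to earlier work. Rates between $(T-t)^{-1/2}$ and $(T-t)^{-1}$ were found by
Le Coz, Martel and Rapha\"el \cite{lmr} and by Matsui \cite{matsui}, for perturbations of NLS that break
the scaling. We know of no earlier example for a pseudo-conformally invariant NLS. For $c=0$, Merle
\cite{merle} constructed solutions blowing up at several points, and Martel and Rapha\"el \cite{martel}
constructed bubbles of equal size colliding at one point. The first law in \eqref{newton} is well known
for smooth potentials \cite{bj}. For Hartree equations, solitons following $n$-body orbits were
constructed in \cite{kmr,gsw,sw}, which gives collisions at the pseudo-conformal rate.

Our construction follows the scheme of \cite{merle,kmr,rs}: we build an accurate approximate solution and
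solve backwards from it. The energy--Morawetz functional of \cite{rs} is adapted to a single scale. We
replace it by a scale-invariant quadratic form which is essentially the $L^2$ norm away from the solitons
(Lemma~\ref{number.lem}). This is Bogoliubov's number of quasi-particles; related localization
properties of spectral projections appear in \cite{bp,cuccagna}.

The proof of Theorem~\ref{min.thm} uses two ideas that appear in recent work on the case $c=0$. Kwak and
Kwon \cite{kk} exclude self-similar blow-up by using the pseudo-conformal symmetry and the unique
continuation theory of Ionescu and Kenig \cite{ik}. Zhang \cite{zhang} controls the nonlinear term of a
degenerate virial identity after integration in time, when the local mass is small. We need such an
estimate up to the mass $M_0$, and obtain it from Dodson's theorem \cite{dodson}. A convexity argument
then handles the threshold itself.

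\subsection{The critical coupling and open questions}
Theorems~\ref{spiral.thm} and~\ref{exp.thm} include $c=c_*$ because our approximate solutions vanish near
the origin. We prove Theorem~\ref{min.thm} only for $c<c_*$. Part (c) identifies the profile and its
distance to the origin. It does not show that $\lambda(t)$ must obey \eqref{theta}, nor that the
solution is determined by its asymptotic parameters. We leave these two questions open.

\section{Construction of approximate solutions}\label{approx.sec}

\subsection{The linearized operator}
We use the real scalar product $\ip uw=\re\int u\bar w\,dx$. We write $\jp y=(1+|y|^2)^{1/2}$ and denote
by $f'(u)$ the real differential of $f$. Let $L=1-\Delta-f'(Q)$, so that
\[
Lw=L_+\re w+iL_-\im w,\qquad L_+=1-\Delta-pQ^{p-1},\qquad L_-=1-\Delta-Q^{p-1}.
\]
The following facts are classical \cite{w85,kwong}. We have $Q\approx\jp y^{-(N-1)/2}e^{-|y|}$ and
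$|\partial^\alpha Q|\lesssim Q$. Moreover $L_-\ge0$, $\ker L_-=\R Q$, $L_+\ge0$ on $Q^\perp$, and
$\ker L_+$ is spanned by $\partial_1Q,\dots,\partial_NQ$. Let $\rho$ be the radial solution of
$L_+\rho=|y|^2Q$ and set, for $1\le l\le N$,
\[
Z_0=\tfrac N2Q+y\cdot\nabla Q,\qquad Z_l=\partial_lQ,\qquad
\wt Z_0=-\tfrac i4|y|^2Q,\qquad\wt Z_l=-\tfrac i2y_lQ.
\]
Then, for $1\le l\le N$ and $0\le\nu\le N$,
\begin{equation}\label{alg}
\begin{gathered}
LZ_0=-2Q,\qquad LZ_l=0,\qquad L\wt Z_\nu=iZ_\nu,\qquad L\rho=4i\wt Z_0,\\
\ip{|y|^2Q}{Z_0}=-2\ip\rho Q=-\|yQ\|_{L^2}^2.
\end{gathered}
\end{equation}

\subsection{Moving frames}
To treat Theorems~\ref{spiral.thm} and~\ref{exp.thm} together, let $(a,R(t),\tau(t))$ be one of
\begin{equation}\label{frames}
\Big(\frac12,\ \sqrt{T-t},\ \log\frac1{T-t}\Big),\qquad(0,\ 1,\ t),\qquad\Big(0,\ T-t,\ \frac1{T-t}\Big).
\end{equation}
In each case $\ddot R=-a^2R^{-3}$ and $\dot\tau=R^{-2}$. For large $\tau$ we have $e^{-\tau}\le R\le1$
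and $|R\dot R|\le1$. A dot denotes $d/dt$, and a prime on a function of $\tau$ denotes $d/d\tau$.

Given smooth $Y(\tau)\in\rn\setminus\{0\}$ and $\ell(\tau)>0$, put $X=RY$, $\lambda=R\ell$ and
$\partial_s=\lambda^2\partial_t=\ell^2\partial_\tau$. Choose $\gamma$ with
$\dot\gamma=\lambda^{-2}+\frac14|\dot X|^2+W(X)$, and define an isometry of $L^2$ by
\[
(\cT v)(x)=\lambda^{-N/2}e^{i\Phi}v\Big(\frac{x-X}\lambda\Big),\qquad
\Phi=\gamma+\frac12\dot X\cdot(x-X)+\frac{\dot\lambda}{4\lambda}|x-X|^2.
\]
Since $R^3\ddot X=Y''-a^2Y$ and $R^3\ddot\lambda=\ell''-a^2\ell$, a direct computation gives
\begin{equation}\label{conj}
(i\partial_t+\Delta+W)\cT v=\lambda^{-2}\cT(i\partial_s+\Delta-1+V)v,\qquad f(\cT v)=\lambda^{-2}\cT f(v),
\end{equation}
where
\[
V(\tau,y)=\ell^2\big(W(Y+\ell y)-W(Y)\big)-\tfrac12\ell^3(Y''-a^2Y)\cdot y-\tfrac14\ell^3(\ell''-a^2\ell)|y|^2.
\]
The Taylor expansion of $V$ at $y=0$ is
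\begin{equation}\label{taylor}
\ell^3P_1\cdot y+\ell^3P_2|y|^2+\ell^4q_Y(y)+\sum_{|\alpha|\ge3}\ell^{2+|\alpha|}\frac{\partial^\alpha W(Y)}{\alpha!}y^\alpha.
\end{equation}
Here $q_Y(y)=\frac12\nabla^2W(Y)(y,y)-\frac1{2N}\Delta W(Y)|y|^2$ has mean zero on spheres, and
\[
P_1=\nabla W(Y)+\tfrac12(a^2Y-Y''),\qquad P_2=\tfrac1{2N}\Delta W(Y)\ell+\tfrac14(a^2\ell-\ell'').
\]
As $\Delta W=2c(4-N)|x|^{-4}$, both $P_1$ and $P_2$ vanish when $(Y,\ell)$ is equal to
\begin{equation}\label{orbit}
\begin{gathered}
Y^0(\tau)=r\big(\cos(\Omega\tau)e+\sin(\Omega\tau)e'\big),\qquad\delta(\tau)=\kappa e^{-\sigma\tau},\\
\text{where}\quad\frac{4c}{r^4}=\Omega^2+a^2,\qquad\sigma^2=\frac{4a^2+(4-N)\Omega^2}N.
\end{gathered}
\end{equation}
We always assume that $\kappa>0$ and $\sigma>0$.

\subsection{Expansion to all orders}
Fix a smooth radial function $0\le\varphi\le1$, equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$.
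Replacing $\varphi$ by $e^{1-1/\varphi}$, we may assume that all its positive powers are smooth. Set
$\chi(\tau,y)=\varphi(y/\tau^2)$.

\begin{proposition}\label{approx.prop}
Let $(Y^0,\delta)$ be as in \eqref{orbit} and let $A>0$. There exist $\tau_0$ and smooth functions
$Y(\tau)$, $\ell(\tau)$, $v(\tau,y)$ with the following properties for $\tau\ge\tau_0$. The implicit
constants do not depend on $A$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\partial_\tau^j(Y-Y^0)|+|\partial_\tau^j(\ell-\delta)|\le\delta^{3/2}$ for $j\le2$, and
$|V|\lesssim\ell^4\jp y^2$ for $\ell|y|\le r/2$.
\item $v$ is supported in $|y|\le2\tau^2$, $f(v)$ is smooth, and
$|\partial_y^\alpha v|\lesssim|v|^{1-1/N}$ for $|\alpha|\le2$.
\item $\|v-Q\|_{H^1}+\|f'(v)-f'(Q)\|_{L^\infty}\lesssim\ell^4$.
\item The error $\psi=(i\partial_s+\Delta-1+V)v+f(v)$ satisfies $\|\psi\|_{H^2}\le e^{-2A\tau}$.
\end{enumerate}
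\end{proposition}

\begin{proof}
\emph{Step 1: Two linear problems.}
Let $\cS^n$ be the class of smooth functions of $\tau\gg1$, each derivative of which is
$O(\tau^m\delta^n)$ for some $m$. Let $\cY^n$ be the class of smooth functions of $(\tau,y)$, each
derivative of which is $O(\tau^m\jp y^m\delta^nQ)$ for some $m$.

If $F\in\cY^n$ is real and orthogonal to $\ker L_\pm$ for every $\tau$, then $L_\pm^{-1}F\in\cY^n$.
Indeed, elliptic regularity bounds all Sobolev norms of $L_\pm^{-1}F$. The decay follows from the maximum
principle, since $L_\pm(|y|^{m+1}e^{-|y|})\ge|y|^me^{-|y|}$ for large $|y|$. Derivatives are treated
inductively, by differentiating the equation.

Next, a linear differential system $z'=Mz+F$ with constant coefficients and $F\in\cS^n$ has a solution in
$\cS^n$. To see this, apply Duhamel's formula on each Jordan block. Integrate from $+\infty$ if the
eigenvalue has real part larger than $-n\sigma$, and from a finite time otherwise.

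\medskip\noindent\emph{Step 2: The truncated equation.}
Fix a large integer $n_*$. Let $V_*$ be the part of \eqref{taylor} of degree at most $n_*$. Let
$\cN_*(h)=Q^pP(h/Q)$, where $P(z)$ collects the terms of degree $2$ to $n_*$, in $z$ and $\bar z$, of the
Taylor expansion of $f(1+z)$. For a triple $(Y,\ell,h)$ define
\[
\cR=i\ell^2\partial_\tau h-Lh+V_*(Q+h)+\cN_*(h),\qquad d=\|Q+h\|_{L^2}^2-\|Q\|_{L^2}^2.
\]
We claim that for $5\le n\le n_*$ there is a triple such that
\begin{equation}\label{induct}
Y-Y^0\in\cS^2,\qquad\ell-\delta\in\cS^2,\qquad h-h_0\in\cY^5,\qquad\cR\in\cY^n,\qquad d\in\cS^n,
\end{equation}
where $h_0=\delta^4L_+^{-1}(q_{Y^0}Q)$. For $n=5$ take $(Y^0,\delta,h_0)$, noting that
$2\ip{h_0}Q=-\delta^4\ip{q_{Y^0}Q}{Z_0}=0$.

Assume \eqref{induct} for some $n<n_*$. Multiply $\cR$ by $Q+\bar h$, integrate and take the imaginary
part. Since $f(1+z)(1+\bar z)$ is real, the result is $\frac12\ell^2d'$ modulo $\cS^{4(n_*+1)}$. As
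$h\in\cY^4$, this yields
\begin{equation}\label{solv}
\ip{\im\cR}Q\in\cS^{n+2}.
\end{equation}
Now replace the triple by $(Y+\eta,\ell+\zeta,h+g)$, with $\eta,\zeta\in\cS^{n-3}\subset\cS^2$ and
$g\in\cY^n$. Note that $P_1,P_2\in\cS^2$ by \eqref{induct}. Therefore, modulo $\cS^{n+1}$, the
coefficients $\ell^3P_1$ and $\ell^3P_2$ increase by
\begin{equation}\label{jacobi}
b_1=\delta^3\big(\nabla^2W(Y^0)\eta+\tfrac12(a^2\eta-\eta'')\big),\qquad
b_2=\tfrac14\delta^3(\sigma^2\zeta-\zeta'').
\end{equation}
To the same accuracy, $\ell^4q_Y$ increases by $4\delta^3\zeta q_{Y^0}$ and the other coefficients of
$V_*$ are unchanged. The terms $i\ell^2\partial_\tau h$, $V_*h$ and $\cN_*(h)$ change by elements of
$\cY^{n+2}$. Hence, modulo $\cY^{n+1}$ and $\cS^{n+1}$, the new values of $\cR$ and $d$ are
\[
F+i\im\cR-Lg\quad\text{and}\quad d+2\ip gQ,\qquad\text{where}\quad
F=\re\cR+\big(b_1\cdot y+b_2|y|^2+4\delta^3\zeta q_{Y^0}\big)Q.
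\]
First choose $b_1,b_2\in\cS^n$ so that $\ip F{\nabla Q}=0$ and $\ip F{Z_0}=d$. This is possible by
\eqref{alg}, and these conditions do not involve the term $\zeta q_{Y^0}$. Next solve \eqref{jacobi} for
$\eta,\zeta\in\cS^{n-3}$ by Step~1; the equation for $\eta$ has constant coefficients in the frame
rotating with $Y^0$. Finally let $\re g=L_+^{-1}F$, and let $\im g$ be $L_-^{-1}$ applied to the
projection of $\im\cR$ on $Q^\perp$. Then $2\ip gQ=-\ip F{Z_0}=-d$. In view of \eqref{solv}, we obtain
\eqref{induct} with $n+1$.

\medskip\noindent\emph{Step 3: Conclusion.}
Take $n=n_*$ and $v=\chi(Q+h)$. Property (a) follows from \eqref{induct} and Taylor's formula. On
$|y|\le2\tau^2$, each derivative of $h/Q$ is $O(\tau^m\delta^4)$. Thus $|Q+h|\approx Q$ there, and
$f(v)=\chi^pf(Q+h)$. This gives (b), since $|\partial^\alpha\chi|\lesssim\chi^{1-1/N}$. On
$|y|\le\tau^2$ we have $|f'(v)-f'(Q)|\lesssim Q^{p-1}|h/Q|$, while the region $|y|\ge\tau^2$ contributes
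terms which decay faster than any exponential in $\tau$. This gives (c). The constants depend only on
$h_0$ once $\tau_0$ is large. For the same reasons, the two Taylor remainders and the errors due to
$\chi$ are $O(\tau^m\delta^{n_*})$ in $H^2$. So (d) holds if $\sigma n_*>2A$.
\end{proof}

\section{Construction of blow-up solutions}\label{constr.sec}

\subsection{A conserved $L^2$ norm for the linearized flow}
On $Q^\perp$ the form $\ip{Lw}w$ is nonnegative, with null space spanned by $iQ,Z_0,\dots,Z_N$. No nonzero
element of this span is orthogonal to all of $i\rho,i\wt Z_0,\dots,i\wt Z_N$. It follows as usual
\cite{w85,rs} that, for a large constant $C_1$, the operator
\[
\wt Lw=Lw+C_1\sum_{z\in\{Q,\,i\rho,\,i\wt Z_0,\dots,\,i\wt Z_N\}}\ip wz\,z
\]
satisfies $\ip{\wt Lw}w\gtrsim\|w\|_{H^1}^2$. We write $\|z\|_*=\|\jp y^2z\|_{H^1}$.

\begin{lemma}\label{number.lem}
There is a symmetric real-linear operator $K$ on $L^2$ such that, for all $w\in H^1$,
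\[
\|Kw\|_*\lesssim\|w\|_{L^2},\qquad\ip{(1+K)w}w\gtrsim\|w\|_{L^2}^2,\qquad\ip{i\wt Lw}{(1+K)w}=0.
\]
\end{lemma}

\begin{proof}
Write $\wt L=1-\Delta+B$, and note that $\jp y^2B$ is bounded on $L^2$. For $\xi\in\R$, the Lax--Milgram
theorem shows that $G_\xi=(\wt L+i\xi)^{-1}$ exists and is bounded uniformly in $\xi$. Its adjoint is
$G_{-\xi}$. With $G^0_\xi=(1-\Delta+i\xi)^{-1}$ we have $G_\xi=G_\xi^0-G_\xi^0BG_\xi$, and hence
$\|G_\xi\|_{L^2\to L^2}\lesssim\jp\xi^{-1}$. The Fourier transform gives
$\|G^0_\xi z\|_*\lesssim\jp\xi^{-1/2}\|\jp y^2z\|_{L^2}$. Therefore
$\|(G_\xi-G_\xi^0)w\|_*\lesssim\jp\xi^{-3/2}\|w\|_{L^2}$, and
\[
K_1=\frac1\pi\int_\R(G_\xi-G^0_\xi)\,d\xi
\]
is a symmetric compact operator with $\|K_1w\|_*\lesssim\|w\|_{L^2}$. Since
$\frac1\pi\int_{-n}^nG^0_\xi\,d\xi\to1$ strongly, $1+K_1$ is the strong limit of
$\frac1\pi\int_{-n}^nG_\xi\,d\xi$.

For $w\ne0$ we have $\ip{G_\xi w}w=\ip{G_\xi w}{\wt LG_\xi w}>0$. Thus $1+K_1$ is positive, and it is
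coercive because $K_1$ is compact. Moreover, for $w\in H^2$,
\[
\ip{\wt Lw}{G_\xi(iw)}=\ip{(\wt L-i\xi)w}{G_\xi(iw)}+\xi\ip{iw}{G_\xi(iw)}=\xi\ip{iw}{G_\xi(iw)},
\]
which is odd in $\xi$. Hence $\ip{\wt Lw}{(1+K_1)(iw)}=0$, and this extends to $w\in H^1$ by density.
The operator $Kw=-iK_1(iw)$ has the required properties.
\end{proof}

\subsection{Uniform estimates}
Fix one of the frames \eqref{frames}, and pairs $(Y^0_j,\delta_j)$, $1\le j\le k$, as in \eqref{orbit}.
Assume that there is $d_0>0$ such that $|Y_j^0|\ge5d_0$ and $|Y_j^0-Y_l^0|\ge5d_0$ for all $\tau$ and
$j\ne l$. Apply Proposition~\ref{approx.prop} to each pair and set
\[
U=\sum_j\cT_jv_j,\qquad\Psi=\sum_j\lambda_j^{-2}\cT_j\psi_j.
\]
For large $\tau$ the summands have disjoint supports, away from the origin. Thus
$(i\partial_t+\Delta+W)U+f(U)=\Psi$. On the $j$-th support,
\begin{equation}\label{phase}
\lambda_j|\nabla\Phi_j|\lesssim\ell_j,\qquad\lambda_j^2|\nabla^2\Phi_j|\lesssim\ell_j^2.
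\end{equation}

\begin{proposition}\label{unif.prop}
If $A$ is large enough, there exists $\tau_0$ with the following property. For every $\tau_1>\tau_0$, the
solution $u$ of \eqref{nls} which equals $U$ at $\tau=\tau_1$ exists for $\tau\in[\tau_0,\tau_1]$ and
satisfies
\begin{equation}\label{boot}
\|u-U\|_\cH\le e^{-A\tau}.
\end{equation}
\end{proposition}

\begin{proof}
In this proof, $C$ and the implicit constants are independent of $A$ and $\tau_1$, while $\tau_0$ is large
depending on $A$. By continuity and the blow-up alternative, it suffices to assume \eqref{boot} on a
subinterval $[\tau_*,\tau_1]$ and to improve it there by a factor $\frac12$.

The difference $\eps=u-U$ solves
\[
\partial_t\eps=i\big(\Delta+W+f'(U)\big)\eps+iG,\qquad G=\Psi+\cN,\qquad\cN=f(U+\eps)-f(U)-f'(U)\eps.
\]
If $p\le2$, then $|\cN|\lesssim\min(|\eps|^p,|U|^{p-2}|\eps|^2)$. If $p>2$, then
$|\cN|\lesssim|\eps|^p+|U|^{p-2}|\eps|^2$. Let $q=\min(p,2)>1$, and let $\vartheta$ stand for
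$e^{(C-qA)\tau}$, where $C$ may increase from line to line. Then
$\|G\|_{L^{(p+1)/p}}\le\vartheta$.

\medskip\noindent\emph{Step 1: Decomposition.}
We drop the index $j$ when working near one soliton. Let $\phi(\tau,y)=\varphi(\ell y/d_0)$ and
$\wt\eps=\cT^{-1}\eps$. In the variable $x$, the cutoffs $\phi_j$ have disjoint supports, and $\phi_j=1$
on the support of $\cT_jv_j$. Write
\[
\phi\wt\eps=w+\Pi,\qquad\Pi=b\,iv+\chi\sum_{\nu=0}^N\big(\alpha_\nu Z_\nu+\beta_\nu\wt Z_\nu\big),
\]
with real coefficients determined by
\begin{equation}\label{orth}
\ip w{i\rho}=\ip w{i\wt Z_\nu}=\ip w{iZ_\nu}=0,\qquad0\le\nu\le N.
\end{equation}
By \eqref{alg} and parity, the matrix of scalar products of $(iQ,Z_\nu,\wt Z_\nu)$ with
$(i\rho,i\wt Z_\nu,iZ_\nu)$ is triangular with nonzero diagonal. So the coefficients are well defined,
of class $C^1$, and $O(\|\eps\|_{L^2})$. Set $\mu=\ip{\wt\eps}v$ and
\[
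\eps^\perp=\eps-\sum_j\cT_j\Pi_j,\qquad\xi=(\ell^4b,\ \ell^2\alpha,\ \beta,\ \ell^{-2}\mu),\qquad
\cX^2=\|\eps^\perp\|_{L^2}^2+\sum_j|\xi_j|^2.
\]
Then $w=\phi\cT^{-1}\eps^\perp$, and
\begin{equation}\label{equiv}
\|\eps\|_{L^2}\le e^{C\tau}\cX,\qquad\cX+\|\eps^\perp\|_{L^{p+1}}\le e^{(C-A)\tau}.
\end{equation}
We have $\ip{iv}v=\ip{Z_\nu}Q=\ip{\wt Z_\nu}Q=0$. Proposition~\ref{approx.prop}(c) therefore gives
\begin{equation}\label{wQ}
|\ip wQ|\lesssim|\mu|+\ell^4\big(\|w\|_{L^2}+|\alpha|+|\beta|\big)\lesssim\ell^2\cX.
\end{equation}

\medskip\noindent\emph{Step 2: The coefficients.}
Let $\cD=\partial_s-i(\Delta-1+V+f'(v))$. Since $f'(v)(iv)=if(v)$, we have the exact identity
$\cD(iv)=\psi$. By \eqref{alg} and Proposition~\ref{approx.prop}, up to errors $O(\ell^4)$ in $L^2$,
\[
\cD(\chi Z_0)=-2iv,\qquad\cD(\chi Z_l)=0\quad(l\ge1),\qquad\cD(\chi\wt Z_\nu)=-\chi Z_\nu.
\]
Consequently,
\begin{equation}\label{DPi}
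\cD\Pi=(\partial_sb-2\alpha_0)iv+\chi\sum_\nu\big((\partial_s\alpha_\nu-\beta_\nu)Z_\nu
+(\partial_s\beta_\nu)\wt Z_\nu\big)+O_{L^2}(\ell^2\cX+\vartheta).
\end{equation}
On the other hand, \eqref{conj} yields
\[
\cD(\phi\wt\eps)=g+(\partial_s\phi-i\Delta\phi)\wt\eps-2i\nabla\phi\cdot\nabla\wt\eps,\qquad
g=i\lambda^2\phi\,\cT^{-1}G,\qquad\|g\|_{H^{-1}}\le\vartheta.
\]
The derivatives of $\phi$ are $O(\ell)$. They are supported where $\jp y^{-2}\lesssim\ell^2$ and
$\eps=\eps^\perp$. Integrating by parts in the last term, and using Proposition~\ref{approx.prop}(a),(c),
we obtain for every test function $z$
\begin{equation}\label{weq}
|\ip{\partial_sw+iLw+\cD\Pi}z|\lesssim(\ell^2\cX+\vartheta)\|z\|_*.
\end{equation}
Take $z=iZ$ with $Z\in\{\rho,Z_\nu,\wt Z_\nu\}$. Then $\ip{\partial_sw}z=0$. Also
$\ip{iLw}z=\ip w{LZ}=O(\ell^2\cX)$, by \eqref{alg}, \eqref{orth} and \eqref{wQ}. Inverting the matrix of
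Step~1 in \eqref{DPi}, we get
\begin{equation}\label{mod}
|\partial_sb-2\alpha_0|+|\partial_s\alpha-\beta|+|\partial_s\beta|+\|\cD\Pi\|_{L^2}\lesssim\ell^2\cX+\vartheta.
\end{equation}
Next, apply the identity $\partial_s\ip{iz_1}{z_2}=\ip{i\cD z_1}{z_2}+\ip{iz_1}{\cD z_2}$ to
$z_1=\phi\wt\eps$ and $z_2=iv$. It gives $\partial_s\mu=\ip gv+\ip{i\wt\eps}\psi=O(\vartheta)$. Since
$\partial_\tau=\ell^{-2}\partial_s$ and $|\ell'|\lesssim\ell$, we conclude that
\begin{equation}\label{xi}
|\xi'|\lesssim\cX+\vartheta.
\end{equation}

\medskip\noindent\emph{Step 3: The $L^2$ estimate.}
Define
\[
\mathcal F=\|\eps^\perp\|_{L^2}^2+\sum_j\ip{Kw_j}{w_j}+\sum_j|\xi_j|^2.
\]
As $\|\eps^\perp\|_{L^2}^2\ge\sum_j\|w_j\|_{L^2}^2$, Lemma~\ref{number.lem} shows that
$\mathcal F\approx\cX^2$. From the equation
\[
\partial_t\eps^\perp=i\big(\Delta+W+f'(U)\big)\eps^\perp+iG-\sum_j\lambda_j^{-2}\cT_j\cD_j\Pi_j
\]
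we get
\[
\frac12\frac d{d\tau}\|\eps^\perp\|_{L^2}^2=\sum_j\ell_j^{-2}\ip{if'(v_j)w_j-\cD_j\Pi_j}{w_j}+R^2\ip{iG}{\eps^\perp}.
\]
Here $\ip{if'(v)w}w=-\ip{iLw}w+O(\ell^4\cX^2)$. We differentiate $\ip{Kw}w$ by means of \eqref{weq} with
$z=Kw$. Using also \eqref{equiv}, \eqref{mod} and \eqref{xi}, we find
\[
\frac12\mathcal F'=-\sum_j\ell_j^{-2}\ip{iLw_j}{(1+K)w_j}+O\big(\cX^2+e^{-A\tau}\vartheta\big).
\]
By \eqref{orth}, $Lw=\wt Lw-C_1\ip wQQ$. Lemma~\ref{number.lem} and \eqref{wQ} thus show that the sum is
$O(\cX^2)$. Hence $|\mathcal F'|\le C\mathcal F+e^{-A\tau}\vartheta$. Since $\mathcal F(\tau_1)=0$,
Gronwall's lemma and \eqref{equiv} give, for $A$ large,
\begin{equation}\label{L2}
\|\eps\|_{L^2}^2\le e^{(C-(1+q)A)\tau}.
\end{equation}

\medskip\noindent\emph{Step 4: The energy estimate.}
Let $\mathcal E=E(u)-E(U)-\ip{E'(U)}\eps$, where $E'(U)=-\Delta U-WU-f(U)$ is smooth and compactly
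supported in $\rn\setminus\{0\}$. We have $i\partial_tU=E'(U)+\Psi$ and
$i\partial_t\eps=E''(U)\eps-\cN-\Psi$. Since $E(u)$ is conserved, these equations give
\[
\dot{\mathcal E}=\ip{iE'(U)}\cN+\ip{E''(U)(i\Psi)}\eps.
\]
By Proposition~\ref{approx.prop}(b) and \eqref{phase}, $|E'(U)|\le e^{C\tau}|U|^{1-1/N}$. In particular
$|E'(U)||U|^{p-2}\le e^{C\tau}$ where $U\ne0$. Therefore
\[
|\dot{\mathcal E}|\le e^{C\tau}\big(\|\eps\|_{L^2}^2+\|\eps\|_{L^{p+1}}^{p+1}+e^{-2A\tau}\|\eps\|_{L^2}\big),
\qquad|H(\eps)-2\mathcal E|\le e^{C\tau}\big(\|\eps\|_{L^2}^2+\|\eps\|_{L^{p+1}}^{p+1}\big).
\]
Integrate from $\tau_1$, where $\mathcal E=0$, and use \eqref{boot} and \eqref{L2}. We obtain
$\|\eps\|_\cH^2\le e^{(C-(1+q)A)\tau}$. If $(q-1)A>C+1$ and $\tau_0$ is large, this is at most
$\frac14e^{-2A\tau}$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorems~\ref{spiral.thm} and~\ref{exp.thm}]
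Apply Proposition~\ref{unif.prop} with $\tau_1=n$ to obtain solutions $u_n$. On compact time intervals
they are bounded in $\cH$, and $\partial_tu_n$ is bounded in $\cH^*$. Along a subsequence,
$u_n(t)\rightharpoonup u(t)$ in $\cH$ for every $t$. The convergence is strong in
$L^2_{\rm loc}(\rn\setminus\{0\})$, so $f(u_n(t))\rightharpoonup f(u(t))$ in $L^{(p+1)/p}$. Thus $u$ is a
weak solution, and by uniqueness it is continuous in $\cH$. It satisfies \eqref{boot} for all
$\tau\ge\tau_0$.

By Proposition~\ref{approx.prop}, $\ell_j/\delta_j\to1$, $(Y_j-Y_j^0)/\delta_j\to0$ and $v_j\to Q$ in
$H^1$. Together with \eqref{phase}, this proves \eqref{asym} with centres $RY_j^0$ and widths
$R\delta_j$. In the first frame of \eqref{frames}, these are the spirals \eqref{spiral} and the functions
$\kappa_j(T-t)^{\theta(\Omega_j)}$. This proves Theorem~\ref{spiral.thm}. For Theorem~\ref{exp.thm}, use
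the other two frames with $k=1$, $\Omega=\sqrt3\,\sigma$ and $\kappa=\|\nabla Q\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{min.thm}\textup{(b)}]
Let $u$ be the solution just constructed in the first frame, with $k=1$. For $t$ near $T$, $U(t)$ is
supported in the unit ball. With $\zeta_n=\min((|x|-1)_+,n)$ we thus have
\[
\Big|\frac d{dt}\|\zeta_nu\|_{L^2}^2\Big|\le4\|\zeta_nu\|_{L^2}\|\nabla(u-U)\|_{L^2},\qquad
\lim_{t\uparrow T}\|\zeta_nu(t)\|_{L^2}=0.
\]
Integrating and letting $n\to\infty$, we get $u(t)\in\Sigma$ and $\|x(u-U)\|_{L^2}\lesssim(T-t)^A$. Hence
$\Gamma(t)\sim M_0^2r^2(T-t)$, so that \eqref{collapse} holds with $D=M_0^2r^2$.

For $b\in\R$ let $S(t)=1+b(T-t)$. The pseudo-conformal transform
\[
S^{-N/2}e^{i\frac{\dot S|x|^2}{4S}}u\Big(T-\frac{T-t}S,\frac xS\Big)
\]
solves \eqref{nls} for $t$ near $T$. Its variance is $D(T-t)+(8E(u)+bD)(T-t)^2$. Its energy is therefore
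$E(u)+bD/8$, which takes every real value.
\end{proof}

\section{Classification of minimal mass falling solutions}\label{class.sec}

In this section $c<c_*$, and all solutions have mass at most $M_0$. We denote by $E_0$ the energy with
$c=0$. By the sharp Gagliardo--Nirenberg inequality \cite{w83}, $E_0(v)\ge0$ whenever
$\|v\|_{L^2}\le M_0$. On a time interval $J$ we use the spaces
\[
\mathbf S=L^{p+1}(J\times\rn),\qquad\mathbf N=L^{(p+1)/p}(J\times\rn)+L^1(J,L^2(\rn)).
\]
We shall need four known results.
\begin{enumerate}[label=(\Roman*)]
\item (Dodson \cite{dodson}.) For $m<M_0$, the solutions of the equation with $c=0$ and mass at most $m$
are global, and their $\mathbf S$ norms are bounded by a constant depending only on $m$.
\item (Stability, see \cite[Theorem~3.7]{kv}.) Let $w\in C(J,L^2)$ be bounded by $\Lambda$ in
$L^\infty L^2\cap\mathbf S$. If $(i\partial_t+\Delta)w+f(w)$ is small in $\mathbf N$, depending only on
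$\Lambda$, then $w$ is within distance $1$ in $\mathbf S$ of the exact solution with the same initial
value. (An error in $L^1L^2$ reduces to one in $L^{(p+1)/p}$ by subtracting its Duhamel integral.)
\item (Ionescu--Kenig \cite[Theorem~2.1]{ik}.) Let $J$ be compact. Let $h$ be smooth and concave, with
$h(z)=z$ for $z\le1$ and $h$ constant for $z\ge2$. There is $C$ such that, for every $\nu\ge0$ and all $n$
large depending on $\nu$, the weight $\varpi=e^{\nu nh(x_1/n)}$ satisfies
\[
\|\varpi w\|_{\mathbf S}\le C\|\varpi(i\partial_t+\Delta)w\|_{\mathbf N}
\]
for all $w\in C(J,L^2)$ which vanish at both ends of $J$ and have $(i\partial_t+\Delta)w\in\mathbf N$.
\item (Weinstein \cite{w86}.) Suppose that $\|v_n\|_{L^2}=M_0$, that $E_0(v_n)$ is bounded and that
$\ell_n=\|\nabla Q\|_{L^2}/\|\nabla v_n\|_{L^2}\to0$. Then
$e^{-i\gamma_n}\ell_n^{N/2}v_n(y_n+\ell_n\cdot)\to Q$ in $H^1$, for some $\gamma_n\in\R$ and $y_n\in\rn$.
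\end{enumerate}

\subsection{A virial estimate in half-spaces}
For a unit vector $e$ and $b>0$, write $z=x\cdot e-b$ and $\partial_e=e\cdot\nabla$. Let $g(z)$ vanish for
$z\le0$, with $g''(z)=z_+^4/(1+z^4)$. Thus $g\approx\min(z_+^6,z_+^2)$. For a solution in $\Sigma$, the
function $\Gamma_g(t)=\int g(z)|u|^2dx$ satisfies the usual virial identity
\begin{equation}\label{virial}
\Gamma_g''=4\int g''|\partial_eu|^2-\frac4{N+2}\int g''|u|^{p+1}+\int\big(2g'\partial_eW-g''''\big)|u|^2.
\end{equation}
The last integral is bounded by a constant depending on $b$.

\begin{lemma}\label{virial.lem}
Let $b>0$ and $m<M_0$. There is $C$ such that every solution $u\in C([t_1,t_2],\Sigma)$ with
$t_2-t_1\le2$ and $\sup_t\|u(t)\|_{L^2(z>0)}\le m$ satisfies
\[
\int_{t_1}^{t_2}\!\!\int g''\big(|\partial_eu|^2+|u|^{p+1}\big)\,dx\,dt\le\Gamma_g'(t_2)-\Gamma_g'(t_1)+C.
\]
\end{lemma}

\begin{proof}
Put $\mathfrak e=|\partial_eu|^2+|u|^{p+1}$. Let $S_1=\{z\ge1\}$, and let
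$S_\varrho=\{\varrho\le z\le2\varrho\}$ for $\varrho=\frac12,\frac14,\dots$. Let $S'_\varrho$ be the
$\varrho/2$-neighbourhood of $S_\varrho$. We claim that there is $C_m$, depending only on $m$, with the
following property. For each $\Lambda\ge1$ there is $\eta>0$ such that, for all $\varrho$ and all
intervals $J\subset[t_1,t_2]$,
\begin{equation}\label{claim}
|J|\le\eta\varrho^2\ \text{ and }\ \int_J\int_{S'_\varrho}\mathfrak e\le\Lambda
\qquad\Longrightarrow\qquad\int_J\int_{S_\varrho}|u|^{p+1}\le C_m.
\end{equation}
Divide $S'_\varrho\setminus S_\varrho$ into $n$ layers of equal width, according to the distance to
$S_\varrho$. On one of them, the space-time integral of $|u|^{p+1}$ is at most $\Lambda/n$. Let $\zeta(z)$
be a cutoff which decreases from $1$ to $0$ across this layer. Then $w=\zeta u$ has mass at most $m$,
satisfies $\|w\|_{\mathbf S}^{p+1}\le\Lambda$, and solves
\[
(i\partial_t+\Delta)w+f(w)=(\zeta^p-\zeta)f(u)+\big(2\zeta'\partial_eu+\zeta''u-W\zeta u\big).
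\]
The norm of the right-hand side in $\mathbf N$ is
\[
\lesssim(\Lambda/n)^{p/(p+1)}+n(\eta\Lambda)^{1/2}+n^2\eta+\eta b^{-2}.
\]
Choose $n$ large and then $\eta$ small. Then (I) and (II) give \eqref{claim}.

For each $\varrho$, we can divide $[t_1,t_2]$ into at most
$1+2\eta^{-1}\varrho^{-2}+\Lambda^{-1}\iint_{S'_\varrho}\mathfrak e$ intervals as in \eqref{claim}.
Multiply the resulting bound by $\varrho^4$ and sum over $\varrho$. Since
$\sum\varrho^4\mathbf 1_{S_\varrho}\approx\sum\varrho^4\mathbf 1_{S'_\varrho}\approx g''$, we find
\[
\iint g''|u|^{p+1}\lesssim\frac{C_m}\Lambda\iint g''\mathfrak e+C_m(1+\eta^{-1}).
\]
For $\Lambda$ large this gives $\iint g''|u|^{p+1}\le\iint g''|\partial_eu|^2+C$. The lemma follows by
integrating \eqref{virial}.
\end{proof}

\subsection{Compactness and unique continuation}
The next result says that an amount of mass below $M_0$ cannot enter a half-space away from the origin and
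then leave it entirely.

\begin{proposition}\label{half.prop}
Let $u_n\in C(I_n,\Sigma)$ be solutions with uniformly bounded variance, where
$I_n=[\alpha_n,\beta_n]\subset[-1,1]$, $\alpha_n\to\alpha$ and $\beta_n\to\beta>\alpha$. Let $b>0$, and let
$\mathcal O$ be an open subset of the unit sphere. Assume that, for every $e\in\mathcal O$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\limsup_n\sup_{t\in I_n}\|u_n(t)\|_{L^2(z>0)}<M_0$;
\item $\|z_+u_n(\alpha_n)\|_{L^2}+\|z_+u_n(\beta_n)\|_{L^2}\to0$.
\end{enumerate}
Then $\sup_{t\in I_n}\|z_+u_n(t)\|_{L^2}\to0$ for every $e\in\mathcal O$.
\end{proposition}

\begin{proof}
Fix $e\in\mathcal O$, and let $\Gamma_n=\int g(z)|u_n|^2dx$. For every $\eta>0$ we have
$z_+^2\le\eta+C_\eta g$. It is thus enough to prove that $\sup_{I_n}\Gamma_n\to0$, and we may pass to
subsequences to do so.

\medskip\noindent\emph{Step 1: Uniform bounds.}
Choose $0<\eta_n\to0$ such that $\Gamma_n\le\eta_n$ at both ends of $I_n$. Since $\Gamma_n\ge0$, there are
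$t_1\in[\alpha_n,\alpha_n+\eta_n]$ and $t_2\in[\beta_n-\eta_n,\beta_n]$ with $\Gamma_n'(t_1)\ge-1$ and
$\Gamma_n'(t_2)\le1$. By Lemma~\ref{virial.lem}, $\Gamma_n'\le C$ before $t_2$ and $\Gamma_n'\ge-C$ after
$t_1$. With $J_n=[\alpha_n+\eta_n,\beta_n-\eta_n]$, we obtain
\begin{equation}\label{bounds}
\begin{gathered}
\int_{J_n}\int g''\big(|\partial_eu_n|^2+|u_n|^{p+1}\big)\le C,\qquad|\Gamma_n'|\le C\ \text{ on }J_n,\\
\Gamma_n(t)\le\eta_n+C\dist(t,\partial I_n)\ \text{ on }I_n.
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 2: Tightness.}
Let $\varrho\ge2$. Let $\zeta$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$.
The function $w=\zeta(z/\varrho)u_n$ has mass $O(1/\varrho)$. By \eqref{bounds}, it solves
$(i\partial_t+\Delta+|u_n|^{p-1})w=O(1/\varrho)$ in $L^1(J_n,L^2)$, and $|u_n|^{p-1}$ is bounded in
$L^{(N+2)/2}_{t,x}$ on its support. Strichartz estimates on a bounded number of subintervals give
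$\|w\|_{\mathbf S}\lesssim1/\varrho$ on $J_n$.

Now use \eqref{virial} with the weight $g_\varrho(z)=\varrho^2g(z/\varrho-1)$. The negative part of its
right-hand side has integral $O(\varrho^{-2})$ over $J_n$. Since $g_\varrho\lesssim g$, the moment
$\int g_\varrho|u_n|^2$ is $O(\eta_n)$ at both ends of $J_n$. Since $g\lesssim g_\varrho$ for
$z\ge2\varrho$, it follows that
\begin{equation}\label{tight}
\sup_{t\in J_n}\int_{z>2\varrho}g|u_n|^2dx\lesssim\eta_n+\varrho^{-2}.
\end{equation}

\medskip\noindent\emph{Step 3: The limit vanishes.}
A compact subset of $\{z>0\}$ lies in $\{x\cdot e'>b\}$ for all $e'$ near $e$. Apply \eqref{bounds} with $N$
linearly independent such directions. It shows that $\nabla u_n$ is bounded in
$L^2_{\rm loc}((\alpha,\beta)\times\{z>0\})$. By the Aubin--Lions lemma, a subsequence of $u_n$ converges in
this space, and almost everywhere, to a distributional solution $u_\infty$ of \eqref{nls}.

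Let $\zeta(z)$ be smooth, equal to $0$ for $z\le s$ and to $1$ for $z\ge s'$, where $0<s<s'$. Then
$w=\zeta u_\infty\in L^\infty L^2\cap\mathbf S$ solves
\[
(i\partial_t+\Delta)w=-\big(W+|u_\infty|^{p-1}\big)w+F,\qquad F=2\zeta'\partial_eu_\infty+\zeta''u_\infty\in L^1L^2.
\]
The potential $W+|u_\infty|^{p-1}$ belongs to $L^{(N+2)/2}((\alpha,\beta)\times\{z>s\})$. So the right-hand
side is in $\mathbf N$, and $w\in C([\alpha,\beta],L^2)$. The last bound in \eqref{bounds} gives
$w(\alpha)=w(\beta)=0$.

Let $s_*\in[0,\infty]$ be the infimum of the $s>0$ such that $u_\infty=0$ for $z>s$, and suppose that
$s_*>0$. Choose $0<s<s'<s_*$ so that the potential is small in $L^{(N+2)/2}_{t,x}$ on $\{s<z<s_*\}$. Apply
(III) with $z-s'$ in place of $x_1$. The weight is bounded, so H\"older's inequality allows us to absorb the
potential term. As $\varpi\le1$ on $\supp F$, we get $\|\varpi w\|_{\mathbf S}\le2C\|F\|_{L^1L^2}$. Removing
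the truncation of the weight, we see that $\|e^{\nu(z-s')}w\|_{\mathbf S}$ is bounded as $\nu\to\infty$.
Hence $u_\infty=0$ for $z>s'$, a contradiction. Thus $u_\infty=0$.

Combining this with \eqref{tight} and the bound on the variance, we find that $\Gamma_n\to0$ in
$L^1_{\rm loc}(\alpha,\beta)$. By \eqref{bounds}, the convergence is uniform on $I_n$.
\end{proof}

\subsection{Classification}

\begin{proof}[Proof of Theorem~\ref{min.thm}\textup{(a)} and \textup{(c)}]
Let $u$ satisfy \eqref{collapse} with $D>0$ and $\|u\|_{L^2}\le M_0$.

\medskip\noindent\emph{Step 1: Renormalization.}
We use the lens transformation; see for instance \cite{carles}. If $\ddot R=-\frac14R^{-3}$ and
$\dot\tau=R^{-2}$, then
\begin{equation}\label{lens}
u(t,x)=R^{-N/2}e^{i\frac{\dot R|x|^2}{4R}}v\Big(\tau,\frac xR\Big)
\end{equation}
solves \eqref{nls} if and only if $i\partial_\tau v+\Delta v+(W+\frac1{16}|y|^2)v+f(v)=0$. Take
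$R=(\Gamma/D)^{1/2}$ and $\tau(t_0)=0$. This defines $v\in C([0,\infty),\Sigma)$ with
$\|yv(\tau)\|_{L^2}^2=D$ for all $\tau$.

Given $\tau_n>0$, apply \eqref{lens} to $v$ again, now with
\[
R=R_0(t)=\Big(\frac{1-t^2}2\Big)^{1/2},\qquad\tau=\tau_n+\log\frac{1+t}{1-t}.
\]
We obtain a solution $u_n$ of \eqref{nls} on $[t_n,1)$, where $t_n=-\tanh(\tau_n/2)$. Its variance is
$D(1-t^2)/2$, so its energy is $-D/16$. Evaluating at $t=0$ gives $E(v(\tau_n))=-D/32$. Thus $E(v)$ is
constant.

\medskip\noindent\emph{Step 2: Proof of \textup{(a)}.}
Suppose that $\|u\|_{L^2}<M_0$, and let $\tau_n\to\infty$. Proposition~\ref{half.prop} applies on
$I_n=[t_n,1-\frac1n]$, for every $b>0$ and every direction. Using the coordinate directions and their
opposites, we get $D/2=\lim\|xu_n(0)\|_{L^2}^2\le Nb^2M_0^2$ for every $b>0$. This is a contradiction, so
$D=0$ below the mass $M_0$. The rest of (a) follows from \eqref{collapse} and the inequality
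$\frac N2\|u\|_{L^2}^2\le\|xu\|_{L^2}\|\nabla u\|_{L^2}$.

\medskip\noindent\emph{Step 3: Concentrated states.}
From now on $\|u\|_{L^2}=M_0$. Set $r=\sqrt D/M_0$ and
\[
Y(\tau)=M_0^{-2}\int y|v|^2dy,\qquad\omega(\tau)=\int|y-Y|^2|v|^2dy=M_0^2\big(r^2-|Y|^2\big).
\]
We claim that there are $\omega_1>0$ and $C$ such that
\begin{equation}\label{conc}
\omega(\tau)\le\omega_1\quad\Longrightarrow\quad E_0(v(\tau))+|Y'(\tau)|\le C.
\end{equation}
Take smooth $\zeta_0,\zeta_1\ge0$ with $\zeta_0^2+\zeta_1^2=1$, where $\zeta_0=1$ near $0$ and $\zeta_0=0$
for $|y|\ge r/2$. The IMS localization formula and the inequality
$1-\zeta_1^{p+1}\le\frac{p+1}2\zeta_0^2$ give
\[
E(v)\ge E_0(\zeta_1v)+\frac12H(\zeta_0v)-\frac12\int|v|^{4/N}|\zeta_0v|^2dy-C.
\]
The first term is nonnegative. If $\omega_1$ is small, so is the mass of $v$ in $|y|\le r/2$. By the
inequalities of H\"older, Sobolev and Hardy, the last integral is then at most $\frac12H(\zeta_0v)$.
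Therefore $H(\zeta_0v)$ is bounded, and so are $\int W|v|^2$ and $E_0(v)=E(v)+\frac12\int W|v|^2$. Finally,
$M_0^2Y'=2\im\int\bar v\nabla v$. As in Banica \cite{banica}, the inequality $E_0(e^{i\xi\cdot y}v)\ge0$ for
all $\xi\in\rn$ gives $|\im\int\bar v\nabla v|\le M_0\sqrt{2E_0(v)}$. This proves \eqref{conc}. In
particular, $\min(\omega,\omega_1)$ is Lipschitz on $[0,\infty)$.

\medskip\noindent\emph{Step 4: Limit measures.}
We shall prove that $\omega(\tau)\to0$. Suppose instead that $\inf_n\omega(\tau_n)>0$ for some
$\tau_n\to\infty$. Along a subsequence, the functions
$t\mapsto\min(\omega,\omega_1)\big(\tau_n+\log\frac{1+t}{1-t}\big)$ converge locally uniformly on $(-1,1)$
to a function $\omega_\infty$. Let $(\alpha,\beta)$ be the component of $\{\omega_\infty>0\}$ containing $0$.

Set $\alpha_n=\alpha$ if $\alpha>-1$, and $\alpha_n=t_n$ otherwise. Set $\beta_n=\beta$ if $\beta<1$, and
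$\beta_n=1-\frac1n$ otherwise. After a further extraction, there are points $X_\pm$ such that
\begin{equation}\label{ends}
\|(x-X_-)u_n(\alpha_n)\|_{L^2}+\|(x-X_+)u_n(\beta_n)\|_{L^2}\to0.
\end{equation}
Here $X_-=0$ if $\alpha=-1$, and $X_+=0$ if $\beta=1$.

Let $\cM$ be the set of all weak limits of measures $|u_{n_j}(s_j)|^2dx$, where $n_j\to\infty$ and
$s_j\in I_{n_j}=[\alpha_{n_j},\beta_{n_j}]$. This set is weakly compact, and its elements have total mass
$M_0^2$. For $b$ large, the bound on the variance and \eqref{ends} allow us to apply
Proposition~\ref{half.prop} in every direction. Hence the elements of $\cM$ are supported in a fixed ball,
and the first and second moments pass to the limit.

The only Dirac masses in $\cM$ are located at $X_\pm$. Indeed, suppose that $s_j\to s$. If
$s\in(\alpha,\beta)$, the limit has centred second moment at least $R_0(s)^2\omega_\infty(s)>0$. If
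$s=\pm1$, the limit is located at $0$. If $s=\alpha>-1$ or $s=\beta<1$, then by \eqref{conc} the centres of
mass of the $u_n$ are uniformly Lipschitz near $s$, and \eqref{ends} identifies the point.

\medskip\noindent\emph{Step 5: Convexity.}
Let $\cK$ be the closed convex hull of the origin and of the supports of all $\mu\in\cM$. We claim that
$\cK$ is the convex hull $\cK_0$ of $\{0,X_-,X_+\}$. If not, by Straszewicz's theorem, $\cK$ has an exposed
point $x_*\notin\cK_0$. That is, there is a unit vector $e$ with $x\cdot e<x_*\cdot e$ for all other
$x\in\cK$.

Since $\cM$ is compact and does not contain a Dirac mass at $x_*$, there is $\eta>0$ such that
$\mu(B(x_*,\eta))\le M_0^2-\eta$ for all $\mu\in\cM$. Choose $b<x_*\cdot e$ close to $x_*\cdot e$. Then, for
all $e'$ near $e$,
\[
\cK\cap\{x\cdot e'\ge b\}\subset B(x_*,\eta),\qquad b>\max(0,\ X_-\cdot e',\ X_+\cdot e').
\]
The inclusion gives hypothesis (i) of Proposition~\ref{half.prop}. The inequality and \eqref{ends} give
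(ii). We conclude that $\cK\subset\{x\cdot e\le b\}$, which contradicts $x_*\in\cK$. So every $\mu\in\cM$ is
supported in $\cK_0$. This set has Lebesgue measure zero, since $N\ge3$.

If $(\alpha,\beta)=(-1,1)$, then $\cK_0=\{0\}$. This is impossible, because the limits at $t=0$ are not
Dirac masses. Otherwise, there is $s\in(\alpha,\beta)$ with $0<\omega_\infty(s)<\omega_1$. By \eqref{conc},
$E_0$ is bounded along $v_n=v(\tau_n+\log\frac{1+s}{1-s})$. If a subsequence of $v_n$ is bounded in $H^1$,
then $\cM$ contains an absolutely continuous measure, which cannot be supported in $\cK_0$. If not, (IV)
shows that the limits at time $s$ are Dirac masses, which contradicts Step~4. Hence $\omega(\tau)\to0$.

\medskip\noindent\emph{Step 6: Conclusion.}
It follows that $|Y(\tau)|\to r$, that $E_0(v(\tau))$ is bounded, and that
$\|\nabla v(\tau)\|_{L^2}\to\infty$. By (IV), there are $\ell(\tau)\to0$ and $\wt Y(\tau)$ such that
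$\ell^{N/2}v(\tau,\wt Y+\ell\,\cdot)\to Q$ in $H^1$, up to a phase. Since $\omega\to0$, we have
$\wt Y-Y\to0$.

Set $X=R\wt Y$ and $\lambda=R\ell$, where $R^2=\Gamma/D\sim T-t$. At the point $x=X+\lambda y$, the phase in
\eqref{lens} equals $\frac14R\dot R|\wt Y+\ell y|^2$. As $R\dot R$ and $\|yv\|_{L^2}$ are bounded and
$\ell\to0$, replacing this phase by its value at $y=0$ causes an error which tends to $0$ in $H^1$. This
proves (c).
\end{proof}

\end{document}
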